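# Twisted Nil terms and the failure of the telescope conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burklund, Hahn, Levy and Schlank proved that, for $\mathbb Z$ acting on $\mathrm{BP}\langle n\rangle$ by Adams operations, $L_{T(n+1)}K(\mathrm{BP}\langle n\rangle^{hp^k\mathbb Z})$ is not $K(n+1)$-local. We give a short proof of this theorem, for all primes $p$, all $n\ge 1$ and all $k\ge 0$. We show that the Nil term of a twisted polynomial ring over $\mathrm{BP}\langle n\rangle$ is $K(n+1)$-acyclic but not $T(n+1)$-acyclic. The argument uses only an $\mathbb E_1$-automorphism of $\mathrm{BP}\langle n\rangle$, which we construct directly.

## 1. Introduction

At each prime $p$ there are two candidates for the category of spectra of height exactly $n+1$. One is defined by Morava $K$-theory $K(n+1)$ and is governed by formal groups. The other is defined by the telescope $T(n+1)$ of a $v_{n+1}$-self map, and records periodic families in stable homotopy. Every $K(n+1)$-local spectrum is $T(n+1)$-local, and Ravenel's telescope conjecture [Rav84] predicted the converse. Mahowald and Miller proved it at height $1$. Burklund, Hahn, Levy and Schlank [BHLS] used algebraic $K$-theory to refute it at every greater height. The purpose of this paper is to simplify the proof of their theorem.

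Let $R=\mathrm{BP}\langle n\rangle$ be an $\mathbb E_3$-$\mathrm{MU}_{(p)}$-algebra form of the truncated Brown–Peterson spectrum, as in [HW].

**Definition.** An *Adams operation* on $R$ is an automorphism $\psi$ of the underlying $\mathbb E_1$-ring which, for some integer $\ell\geq 2$ prime to $p$, acts on each $\pi_{2j}R$ by $\ell^j$.

**Theorem A** (Burklund–Hahn–Levy–Schlank). *Let $p$ be a prime and $n\ge1$. Then $\mathrm{BP}\langle n\rangle$ admits an Adams operation. For the $\mathbb Z$-action generated by any Adams operation, and for every $k\ge0$, the spectrum*
$$L_{T(n+1)}K\big(\mathrm{BP}\langle n\rangle^{hp^k\mathbb Z}\big)$$
*is not $K(n+1)$-local. Hence $\mathrm{Sp}_{K(n+1)}\neq\mathrm{Sp}_{T(n+1)}$.*

The operation of [BHLS, §5] is an Adams operation in this sense, so this statement contains [BHLS, Theorem A]. By purity (Theorem 4.1), it makes no difference whether $R$ is $p$-completed.

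### 1.1. Twisted polynomial rings

We never apply trace methods to $R^{hp^k\mathbb Z}$. We apply them to a connective graded ring instead.

For an automorphism $\theta$ of a ring $B$, let $B_\theta$ be the bimodule $B$ with right action twisted by $\theta$. Its tensor algebra is the twisted polynomial ring $B_\theta[t]=\bigoplus_{w\ge0}B_{\theta^w}$. The twisted Nil term is
$$NK(B;\theta)=\operatorname{cof}\big(K(B)\to K(B_\theta[t])\big).$$

**Theorem B.** *Let $n\geq 1$, and let $\psi$ be an $\mathbb E_1$-automorphism of $R=\mathrm{BP}\langle n\rangle$.*

1. *Every positive integer has a positive multiple $m$ such that $T(n+1)\otimes NK(R;\psi^m)\neq0$.*
2. *If $\psi$ is an Adams operation, then $K(n+1)\otimes NK(R;\psi^m)=0$ for all $m\ge1$.*

Given one Adams operation, this already refutes the telescope conjecture. Theorem A follows because, $T(n+1)$-locally, $K(R^{hp^k\mathbb Z})$ acts unitally on $NK(R;\psi^m)$ whenever $p^k$ divides $m$.

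### 1.2. The proof

Part (2) comes from cyclotomic redshift. After we adjoin all $p$-power roots of unity of height $n$, no positive power of $\psi$ has a fixed point, and so the twisted polynomial ring has no $\mathrm{THH}$ in positive weight.

For part (1), let $V$ be a type $n+1$ complex with self map $v$. We study a summand $\mathcal N_m$ of $\mathrm{TC}(R_{\psi^m}[t])$, assembled from $C_q$-spectra $\mathrm{THH}^{(q)}(R;R_{\psi^m})$ as $q$ runs over the powers of $p$. There are three steps.

* For a *fixed* $q$ and sufficiently divisible $m$, the pigeonhole principle lets us compare $\mathrm{THH}^{(q)}(R;R_{\psi^m})$ with $\mathrm{THH}(R)$, after tensoring with a finite complex.
* The Lichtenbaum–Quillen property of $R$ amounts to a condition on $C_p$ together with the nilpotence of an Euler class. Such nilpotence for $C_q$ can be tested on one subgroup, whose order is *independent of $q$* (Lemma 2.3). Thus a fixed $q$ suffices to bound all the spectra $V/v\otimes\mathcal N_m$ uniformly.
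* There is a $C_q$-equivariant cofiber sequence
$$(\mathcal N_{pqm})_{hC_p}\to\mathcal N_{qm}\to\Sigma\,\mathrm{THH}^{(q)}(R;R_{\psi^m}).$$

If the $\mathcal N_m$ were $T(n+1)$-acyclic, the second step would make the spectra $V\otimes\mathcal N_m$ uniformly bounded. By the other two steps, a single power of $v$ would then vanish $C_q$-equivariantly on $V\otimes\mathrm{THH}(R)$ for every $q$. This contradicts redshift for $R$.

### 1.3. Earlier work

The closest earlier work is [BHLS], of which [Aus] and [Rav26] are expositions. We know of no other proof of Theorem A. The overall strategy here is theirs: a high power of $\psi$ resembles the identity modulo a finite complex, the Lichtenbaum–Quillen theorem of [HW] turns this into telescopic information, and cyclotomic redshift [BMCSY] controls the $K(n+1)$-local side. They also show that the *untwisted* Nil term is nonzero, even $K(n+1)$-locally [BHLS, §3.4].

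Several smaller ideas are borrowed as well.

* The conditions in Definition 2.1, and the arguments for Proposition 2.4 and Lemma 4.3, are adapted from [HW, §3] and [BHLS, §2].
* Norms of finite complexes are used to transport the Segal condition in [BHLS, §4.2].
* The cofiber sequence above is an analog of the Verschiebung sequence for $\mathrm{TR}$ in [AN]; compare [KMN].
* The use of the stable Adams conjecture, and the idea behind Lemma 6.4, come from [BHLS, §5].

No result of [BHLS] is used in our proofs. Passing to twisted polynomial rings removes the need for $\mathrm{THH}$ of cochains on the circle, for trace methods on nonconnective rings, and for the descent formalism. Lemma 2.3 and the cofiber sequence replace the asymptotic constancy theorem, whose proof involves Dehn twists, Bökstedt classes, almost compact cyclotomic spectra and an equivariant $\mathbb E_1\otimes\mathbb A_2$-structure. We do not recover that theorem, nor the height $2$ calculations of [BHLS].

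### 1.4. Contents

Section 2 treats Euler classes, and Section 3 treats $\mathrm{THH}$ of tensor algebras. In Section 4 we prove Theorem B(1). Section 5, which is independent of the others, constructs Adams operations. In Section 6 we prove Theorem B(2) and Theorem A.

### Notations and Conventions

1. We fix $p$, $n\ge1$ and $R$ as above, so $\pi_*R=\mathbb Z_{(p)}[v_1,\dots,v_n]$. A *ring* is an $\mathbb E_1$-ring spectrum.
2. We fix a finite $p$-local spectrum $V$ of type $n+1$ and a $v_{n+1}$-self map $v$ of positive degree. We put $W=V/v$ and $T(n+1)=V[v^{-1}]$.
3. If $U$ is finite of type at least $n+1$, then $\bigoplus_s\pi_s(U\otimes R)$ is finite [MR]. In particular, $R$-modules are $T(n+1)$-acyclic. On $R$-modules, $L_{T(n)}$ and $L_{K(n)}$ agree [Hov].
4. A spectrum is *$b$-truncated* if its homotopy vanishes above degree $b$.
5. A *$G$-spectrum* is an object of $\mathrm{Fun}(BG,\mathrm{Sp})$, unless we call it genuine. We write $\mathrm{Nm}^q$ for the norm from spectra to genuine $C_q$-spectra [HHR], and $\Phi$ for geometric fixed points.
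6. We write $\lambda$ for the standard character of the circle $\mathbb T$ and of its subgroups, and $a\colon S^0\to S^\lambda$ for its Euler class. For $C_p\subseteq G\subseteq\mathbb T$, we embed $G/C_p$ in $\mathbb T$ by the $p$th power map.
7. We say that $a^d$ *vanishes on* $Z$ if $Z\to S^{d\lambda}\otimes Z$ is equivariantly null, and similarly for $v^e$ on $V\otimes Z$. If $a^d$ and $a^{d'}$ vanish on two terms of a cofiber sequence, then $a^{d+d'}$ vanishes on the third. The same holds for $v$.
8. Cyclotomic spectra are $p$-typical and $\mathrm{TC}$ is $p$-completed. For $Y$ bounded below and $p$-complete, [NS] gives
$$\mathrm{TC}(Y)=\operatorname{fib}\big(\varphi^{h\mathbb T}-\mathrm{can}\colon Y^{h\mathbb T}\to(Y^{tC_p})^{h\mathbb T}\big).$$
On connective cyclotomic spectra, $\mathrm{TC}$ takes $(-1)$-connective values and $\mathrm{TC}/p$ preserves colimits [CMM, §2, Theorem 2.7].

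## 2. Nilpotence of Euler classes

In this section we isolate the condition that will make topological cyclic homology bounded, and show that it can be tested on a subgroup of bounded order.

### 2.1. Tame spectra

**Definition 2.1.** Let $q\ge p$ be a power of $p$. A genuine $C_q$-spectrum $X$ is *$(b,d)$-tame* if

1. the fiber of the canonical map $\gamma_X\colon\Phi^{C_p}X\to X^{tC_p}$ is $b$-truncated, and
2. $a^d$ vanishes on the $C_q/C_p$-spectrum $X^{tC_p}$.

The first condition depends only on the restriction of $X$ to $C_p$.

**Lemma 2.2.** *Let $X$ be $(b,d)$-tame, and let $U$ be a finite spectrum with cells in dimensions $\le0$. Then every retract of $\mathrm{Nm}^q(U)\otimes X$ is $(b,d)$-tame.*

*Proof.* The map $\gamma_X$ is obtained by applying $\Phi^{C_p}$ to $X\to F(EC_{q+},X)$. Since $\mathrm{Nm}^q(U)$ is dualizable and $\Phi^{C_p}$ is monoidal, the corresponding map for $\mathrm{Nm}^q(U)\otimes X$ is $\Phi^{C_p}\mathrm{Nm}^q(U)\otimes\gamma_X$. The first factor has underlying spectrum $U^{\otimes q/p}$, whose cells lie in dimensions $\le 0$. So both conditions are preserved, and both pass to retracts. ∎

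The next lemma is the source of all the uniformity in our argument.

**Lemma 2.3.** *Let $d,r\ge1$ and $J=2r(2d+1)$. Let $G\subset\mathbb T$ be a finite $p$-group containing $H=C_{p^J}$, and let $Z$ be a $G$-spectrum whose underlying spectrum is killed by $p^r$. If $a^d$ vanishes on $Z$ as an $H$-spectrum, then $a^{2d}$ vanishes on $Z$ as a $G$-spectrum.*

*Proof.* We use the usual ghost lemma. A $G$-map that is null on a subgroup $H'$ kills every map out of a spectrum induced from $H'$. By induction on skeleta, a composite of $s$ such maps kills every map out of $P_+\otimes Z$, whenever $P$ is a $G$-complex of dimension less than $s$ with all cells of type $G/H'$.

Let $\mu=\lambda^{p^J}$, with Euler class $a_\mu\colon Z\to S^\mu\otimes Z$. The unit circle $S(\mu)$ has cells of type $G/H$, so $a^{2d}$ kills $S(\mu)_+\otimes Z\to Z$. Therefore $a^{2d}$ factors through $a_\mu$.

On the other hand, the maps $z\mapsto z^{p^r}$ factor $a_\mu$ as
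$$Z\to S^{\lambda^{p^r}}\otimes Z\to S^{\lambda^{p^{2r}}}\otimes Z\to\cdots\to S^{\mu}\otimes Z .$$
These $2(2d+1)$ maps are nonequivariantly null: the first is an Euler class, and the others are multiplication by $p^r$. The unit sphere of $(2d+1)\lambda$ is a free $G$-complex of dimension $2(2d+1)-1$. Therefore $a_\mu$ factors through $a^{2d+1}$.

Together these give $a^{2d}=y\circ a^{2d+1}$ for some map $y\colon S^{(2d+1)\lambda}\otimes Z\to S^{2d\lambda}\otimes Z$. That is,
$$(1-y\circ a)\circ a^{2d}=0 .$$
The endomorphism $y\circ a$ is nonequivariantly null, so $1-y\circ a$ is an equivalence. ∎

### 2.2. A boundedness criterion

**Proposition 2.4.** *Let $Y=\bigoplus_{j\ge0}Y_j$ be a bounded below cyclotomic spectrum, killed by a power of $p$, whose Frobenius is induced by $\mathbb T$-maps $\varphi_j\colon Y_j\to Y_{j+1}^{tC_p}$. Suppose that $Y_0^{tC_p}=0$, that each $\varphi_j$ has $b$-truncated fiber, and that $a^d$ vanishes on each $Y_{j+1}^{tC_p}$. Then $\mathrm{TC}(Y)$ is $(b+2d)$-truncated.*

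*Proof.* Put $c=b+2d$, and consider the $\mathbb T$-map
$$\tau_{>c}Y_j\to Y_j\xrightarrow{a^d}S^{d\lambda}\otimes Y_j. \tag{$*$}$$
Its composite with $\varphi_j$ is null, so it lifts to $S^{d\lambda}\otimes\operatorname{fib}(\varphi_j)$. That spectrum is $c$-truncated, so $(*)$ is null. Note also that $(-)^{tC_p}$ takes $a$ to an equivalence, since $S(\lambda)$ is a finite free $C_p$-complex.

For a sequence $Z_\bullet$ of $\mathbb T$-spectra, let
$$Q(Z_\bullet)=\operatorname{cof}\Big(\bigoplus_jZ_j^{tC_p}\to\big(\bigoplus_jZ_j\big)^{tC_p}\Big).$$
The functor $Q$ is exact and takes $a$ to an equivalence. It vanishes on sequences of $c$-truncated spectra, because $BC_p$ has finite skeleta. So $Q$ takes the null map $(*)$ to an equivalence, which forces $Q(Y_\bullet)=0$. The fiber of $\varphi\colon Y\to Y^{tC_p}$ is therefore $\bigoplus_j\operatorname{fib}(\varphi_j)$. It follows that the fiber of $\varphi^{h\mathbb T}$ is $c$-truncated.

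Summing $(*)$ over $j$ shows that $(\tau_{>c}Y)^{tC_p}\to Y^{tC_p}$ is equivariantly null. For $s>c$, every class in $\pi_sY^{h\mathbb T}$ lifts to $(\tau_{>c}Y)^{h\mathbb T}$, and so is killed by $\mathrm{can}$. Hence $\varphi^{h\mathbb T}-\mathrm{can}$ is injective on $\pi_{c+1}$ and bijective on higher homotopy groups. ∎

## 3. THH of tensor algebras

In this section $B$ is any connective ring and $M$ is a $B$-bimodule. Tensor powers of $M$ are taken over $B$. We use cofibrant models in orthogonal spectra and the cyclic bar construction of [ABG+], whose cyclotomic structure agrees with that of [NS] by [DMP+].

### 3.1. The weight decomposition

**Recollection 3.1** (see [LM], [CLM+]). For $q\ge1$, the genuine $C_q$-spectrum $\mathrm{THH}^{(q)}(B;M)$ consists of $q$ copies of $M$, arranged in a circle and joined by bar constructions. It is the realization of
$$[k]\mapsto(M\wedge B^{\wedge k})^{\wedge q}=\mathrm{Nm}^q(M\wedge B^{\wedge k}).$$
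It has the following natural properties.

1. $\mathrm{THH}^{(q)}(B;B)$ is the restriction of $\mathrm{THH}(B)$ to $C_q$, by edgewise subdivision.
2. The restriction of $\mathrm{THH}^{(qs)}(B;M)$ to $C_q$ is $\mathrm{THH}^{(q)}(B;M^{\otimes s})$, by collapsing all but every $s$th bar construction.
3. $\mathrm{THH}^{(q)}(B;U\otimes M)\simeq\mathrm{Nm}^q(U)\otimes\mathrm{THH}^{(q)}(B;M)$ for any spectrum $U$, since the norm is monoidal.
4. The norm diagonal identifies $\Phi^{C_p}\mathrm{THH}^{(pq)}(B;M)$ with $\mathrm{THH}^{(q)}(B;M)$. For $M=B$, this is the cyclotomic structure.

For the rest of the section, $M$ is connective and $A=T_B(M)=\bigoplus_{w\ge0}M^{\otimes w}$. The grading of $A$ splits $\mathrm{THH}(A)$ into weights $\mathrm{THH}(A)_w$. The cyclotomic structure identifies $\Phi^{C_p}$ of weight $pw$ with weight $w$, and $\Phi^{C_p}$ vanishes on weights prime to $p$.

**Construction 3.2.** Let $\mathcal A_q$ be the spectral category with object set $\mathbb Z/q$ and morphisms
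$$\mathcal A_q(i,j)=\bigoplus_{w\equiv j-i \bmod q}M^{\otimes w}.$$
The group $C_q\cong\mathbb Z/q$ acts by translating objects. Reduction of objects gives equivariant functors $\mathcal A_{qs}\to\mathcal A_q$, and $\mathcal A_1=A$.

**Lemma 3.3.** *Let $q\ge1$.*

1. *$\mathrm{THH}(\mathcal A_q)_w=0$ unless $q\mid w$. If $qs\mid w$, then $(\mathrm{THH}(\mathcal A_{qs})_w)_{hC_s}\to\mathrm{THH}(\mathcal A_q)_w$ is an equivalence.*
2. *The inclusion of $\mathcal A_q(0,0)=T_B(M^{\otimes q})$ into $\mathcal A_q$ induces an equivalence on $\mathrm{THH}$ in positive weights.*
3. *There is an equivalence of $(\mathbb T\times C_q)$-spectra*
$$\mathbb T_+\wedge\mathrm{THH}^{(q)}(B;M)\to\mathrm{THH}(\mathcal A_q)_q,$$
*where $g\in C_q$ acts on the source by $(z,x)\mapsto(zg^{-1},gx)$.*
4. *The induced map $\mathbb T_+\wedge_{C_q}\mathrm{THH}^{(q)}(B;M)\to\mathrm{THH}(A)_q$ is an equivalence on underlying spectra and on $\Phi^{C_p}$.*

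*Proof.* Part (1). A summand of the cyclic bar construction of $\mathcal A_q$ is specified by a starting object and a list of weights whose sum is divisible by $q$. Translation permutes the starting objects freely.

Part (2). In the Verdier quotient of $\mathrm{Perf}(\mathcal A_q)$ by the object $0$, the mapping spectrum between objects $0<i,j<q$ is
$$\operatorname{cof}\big(\mathcal A_q(i,0)\otimes_{\mathcal A_q(0,0)}\mathcal A_q(0,j)\to\mathcal A_q(i,j)\big).$$
This map is the inclusion of the weights $w\ge q+j-i$. Its cofiber is $M^{\otimes(j-i)}$ if $i\le j$, and zero otherwise. The quotient thus has a semiorthogonal decomposition into $q-1$ copies of $\mathrm{Perf}(B)$. Since $\mathrm{THH}$ is a localizing invariant [BM], the map
$$\mathrm{THH}(\mathcal A_q(0,0))\oplus\bigoplus_{i\ne0}\mathrm{THH}(B)\to\mathrm{THH}(\mathcal A_q)$$
is an equivalence. The last $q-1$ summands have weight zero.

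Part (3). Placing the $i$th copy of $M$ in $\mathcal A_q(i-1,i)$ maps $\mathrm{THH}^{(q)}(B;M)$ to the $q$-fold edgewise subdivision of $\mathrm{THH}(\mathcal A_q)_q$. Rotating the source corresponds to rotating the target and translating the objects. The $\mathbb T$-equivariant extension of this map therefore has the stated equivariance.

The subdivision homeomorphism comes from the maps of simplices $u\mapsto(u/q,\dots,u/q)$. These are linearly homotopic to the maps $u\mapsto(0,\dots,0,u)$ (compare [BHM, §2]). So our map is nonequivariantly homotopic to the composite
$$\mathrm{THH}^{(q)}(B;M)\xrightarrow{\simeq}\mathrm{THH}(B;M^{\otimes q})\to\mathrm{THH}(T_B(M^{\otimes q}))_1\xrightarrow{\simeq}\mathrm{THH}(\mathcal A_q)_q,$$
whose last arrow is the equivalence of (2). The weight one part of the cyclic bar construction of a tensor algebra is the free cyclic object on the Hochschild complex of the bimodule. Thus the middle arrow exhibits its target as $\mathbb T_+\wedge\mathrm{THH}(B;M^{\otimes q})$, which proves (3).

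Part (4). The statement about underlying spectra follows from (1) and (3). If $p\mid q$, then by Recollection 3.1(4), $\Phi^{C_p}$ takes the map for $q$ to the map for $q/p$. Otherwise $\Phi^{C_p}$ vanishes on both sides. ∎

### 3.2. The $p$-typical Nil term

**Definition 3.4.** The weights $1,p,p^2,\dots$ form a cyclotomic summand of $\mathrm{THH}(A)$. We put
$$\mathcal N(M)=\mathrm{TC}\Big(\bigoplus_{j\ge0}\mathrm{THH}(A)_{p^j}\Big).$$
This is a $(-1)$-connective summand of the cofiber of $\mathrm{TC}(B)\to\mathrm{TC}(A)$.

**Proposition 3.5.** *For each power $q$ of $p$, the group $C_q$ acts on $\mathcal N(M^{\otimes q})$. After $p$-completion, there is a cofiber sequence of $C_q$-spectra*
$$\mathcal N(M^{\otimes pq})_{hC_p}\to\mathcal N(M^{\otimes q})\to\Sigma\,\mathrm{THH}^{(q)}(B;M).$$

*Proof.* Let $Z_q$ be the part of $\mathrm{THH}(\mathcal A_q)$ in weights $q,pq,p^2q,\dots$. It is a cyclotomic spectrum with $C_q$-action, and $\mathrm{TC}(Z_q)\simeq\mathcal N(M^{\otimes q})$ by Lemma 3.3(2).

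By parts (1) and (3) of that lemma, the cofiber of $(Z_{pq})_{hC_p}\to Z_q$ is $\mathbb T_+\wedge\mathrm{THH}^{(q)}(B;M)$. Its $C_p$-Tate construction vanishes. Its $\mathrm{TC}$ is therefore the $p$-completion of its homotopy $\mathbb T$-fixed points, which are $\Sigma\,\mathrm{THH}^{(q)}(B;M)$. Now use that $\mathrm{TC}/p$ preserves colimits. ∎

**Proposition 3.6.** *If $W\otimes\mathrm{THH}^{(p^j)}(B;M)$ is $(b,d)$-tame for every $j\ge1$, then $W\otimes\mathcal N(M)$ is $(b+1+2d)$-truncated.*

*Proof.* Put $X_j=W\otimes\mathrm{THH}^{(p^j)}(B;M)$ and $Y_j=W\otimes\mathrm{THH}(A)_{p^j}$. By Lemma 3.3(4), $Y_j$ is induced from $X_j$. In particular $Y_0^{tC_p}=0$.

Induction from $C_{p^{j+1}}$ to $\mathbb T$ is a colimit over a circle. It therefore commutes with $\Phi^{C_p}$ and $(-)^{tC_p}$, and takes $b$-truncated objects to $(b+1)$-truncated ones. It also commutes with $a$. The Frobenius
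$$Y_j\simeq\Phi^{C_p}Y_{j+1}\to Y_{j+1}^{tC_p}$$
is thus induced from $\gamma_{X_{j+1}}$, and Proposition 2.4 applies with parameters $(b+1,d)$. ∎

## 4. Nil terms and Lichtenbaum–Quillen

In this section we prove Theorem B(1). Throughout, $\psi$ is an arbitrary automorphism of the ring $R$, and we abbreviate
$$X_{q,m}=\mathrm{THH}^{(q)}(R;R_{\psi^m}),\qquad\mathcal N_m=\mathcal N(R_{\psi^m}).$$

### 4.1. Recollections

**Theorem 4.1** ([LMMT], [CMNN], [DGM]). *Let $n\ge1$.*

1. *(Purity.) A ring map that is both a $T(n)$-equivalence and a $T(n+1)$-equivalence induces an equivalence on $L_{T(n+1)}K$.*
2. *For every connective ring $A$, the trace $K(A)\to\mathrm{TC}(A)$ is a $T(n+1)$-equivalence.*

**Theorem 4.2** ([HW, Theorems C and G, and the corollary to Theorem F]).

1. *The Frobenius of $V\otimes\mathrm{THH}(R)$ has bounded above fiber.*
2. *The spectrum $W\otimes\mathrm{TR}(R)$ is bounded.*
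3. *$L_{K(n+1)}K(R)\neq0$.*

In particular, $T(n+1)\otimes\mathrm{TC}(R)\ne0$.

**Lemma 4.3.** *There are integers $b$ and $d\geq 1$ such that $W\otimes\mathrm{THH}(R)$ is $(b,d)$-tame as a $C_{p^j}$-spectrum for every $j\ge1$.*

*Proof.* Let $Y=W\otimes\mathrm{THH}(R)$. The map $\gamma_Y$ is the Frobenius, so $b$ exists by Theorem 4.2(1).

There is a cofiber sequence of $\mathbb T$-spectra $\mathrm{TR}(Y)_{hC_p}\to\mathrm{TR}(Y)\to Y$, and the Tate orbit lemma then gives $Y^{tC_p}\simeq\mathrm{TR}(Y)^{tC_p}$ [AN, §3]. By Theorem 4.2(2), $\mathrm{TR}(Y)$ is a finite extension of shifted $\mathbb F_p$-vector spaces $P$ with trivial action. On $P^{tC_p}$, the map $a$ is induced by the Euler class of $\lambda^p$, which is zero in $H^2(B\mathbb T;\mathbb F_p)$. So a power of $a$ vanishes on $Y^{tC_p}$, even $\mathbb T$-equivariantly. ∎

### 4.2. Removing the twist for one finite group

**Lemma 4.4.** *Let $F$ be a finite spectrum of type at least $n+1$, and let $q$ be a power of $p$. There exist a finite spectrum $U$ with cells in dimensions $\le0$, a map $U\to\mathbb S$, and an integer $m(F,q)\ge1$ such that, in genuine $C_q$-spectra:*

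1. *the map $F\otimes\mathrm{Nm}^q(U)\to F$ has a section;*
2. *$\mathrm{Nm}^q(U)\otimes X_{q,m}\simeq\mathrm{Nm}^q(U)\otimes\mathrm{THH}(R)$ whenever $m(F,q)$ divides $m$.*

*Proof.* Part (1). The duals of a suitable tower of type $n+1$ generalized Moore spectra form a sequence $U_1\to U_2\to\cdots\to\mathbb S$ whose colimit $U_\infty$ satisfies $F\otimes U_\infty\simeq F$ [HS, Propositions 4.22 and 7.10]. Each $U_i$ has cells in dimensions $\le0$.

On geometric fixed points for a subgroup of index $s$, the map $F\otimes\mathrm{Nm}^q(U_\infty)\to F$ becomes $F\otimes U_\infty^{\otimes s}\to F$. It is therefore an equivalence. Since $F$ is compact and the norm preserves sequential colimits, (1) holds for some $U=U_i$.

Part (2). The bimodules $U\otimes R_{\psi^m}$ all have the same finite graded homotopy group. We claim that only finitely many bimodules do, up to equivalence. The ring $R\otimes R^{\mathrm{op}}$ is connective, with $\pi_0=\mathbb Z_{(p)}$ and finitely generated homotopy groups over $\pi_0$. So a bimodule concentrated in one degree is determined by its homotopy group, and a bimodule with finite homotopy has a cell structure with finitely many cells in each dimension. Each of the finitely many $k$-invariants therefore ranges over a finite group, which proves the claim.

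Hence $U\otimes R_{\psi^i}\simeq U\otimes R_{\psi^j}$ for some $i<j$. Tensoring over $R$ with powers of the invertible bimodule $R_\psi$ gives $U\otimes R_{\psi^m}\simeq U\otimes R$ for every multiple $m$ of $j-i$. Now apply Recollection 3.1(1) and (3). ∎

### 4.3. Uniform boundedness

**Proposition 4.5.** *There are integers $c$ and $m_0\ge1$ such that $W\otimes\mathcal N_m$ is $c$-truncated for every positive multiple $m$ of $m_0$.*

*Proof.* Take $(b,d)$ from Lemma 4.3, choose $r$ such that $p^r$ kills $W$, and put $J=2r(2d+1)$. Let $m_0$ be a common multiple of the integers $m(W,p^j)$ for $1\le j\le J+1$. Let $m$ be any multiple of $m_0$.

Suppose first that $1\leq j\le J+1$. By Lemma 4.4, $W\otimes X_{p^j,m}$ is a retract of $\mathrm{Nm}^{p^j}(U)\otimes W\otimes\mathrm{THH}(R)$. By Lemma 2.2, it is $(b,d)$-tame.

Suppose now that $j>J+1$. By Recollection 3.1(2), the restriction of $W\otimes X_{p^j,m}$ to $C_{p^{J+1}}$ is $W\otimes X_{p^{J+1},m'}$ for a multiple $m'$ of $m$. We have just shown this to be $(b,d)$-tame. Applying Lemma 2.3 to $(W\otimes X_{p^j,m})^{tC_p}$, we find that $W\otimes X_{p^j,m}$ is $(b,2d)$-tame.

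Proposition 3.6 now gives the result, with $c=b+1+4d$. ∎

### 4.4. Nonvanishing

*Proof of Theorem B(1).* By Theorem 4.1(2), $\mathcal N_m$ is $T(n+1)$-locally a summand of $NK(R;\psi^m)$. So suppose, for a contradiction, that $T(n+1)\otimes\mathcal N_m=0$ for all positive multiples $m$ of some $m_1$. We may assume that $m_0$ divides $m_1$. Below, $m$ always denotes a positive multiple of $m_1$.

By Proposition 4.5, $v$ acts injectively on $\pi_s(V\otimes\mathcal N_m)$ for $s\ge c$. Every class is $v$-power torsion, so these groups vanish. The spectra $V\otimes\mathcal N_m$ are also uniformly bounded below, so their homotopy lies in a finite interval independent of $m$. Choose $e$ such that the degree of $v^e$ exceeds the length of this interval. For connectivity reasons, $v^e$ then vanishes on $V\otimes\mathcal N_m$ equivariantly for *any* group action on $\mathcal N_m$.

Let $q$ be a power of $p$, and tensor the sequence of Proposition 3.5 with $V$:
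$$(V\otimes\mathcal N_{pqm})_{hC_p}\to V\otimes\mathcal N_{qm}\to\Sigma V\otimes X_{q,m}.$$
Since $v^e$ vanishes $C_q$-equivariantly on the first two terms, $v^{2e}$ vanishes on the $C_q$-spectrum $V\otimes X_{q,m}$.

Now apply Lemma 4.4 with $F=V$, and take $m$ divisible by $m(V,q)$. By part (2) of that lemma, $v^{2e}$ vanishes on the source of
$$V\otimes\mathrm{Nm}^q(U)\otimes\mathrm{THH}(R)\to V\otimes\mathrm{THH}(R).$$
This map commutes with $v$, and it has a section by part (1). Hence $v^{2e}$ vanishes on $Y=V\otimes\mathrm{THH}(R)$ as a $C_q$-spectrum. This holds for every $q$, with the same $e$. It therefore holds for $Y^{tC_p}$ as well.

For a $p$-complete $\mathbb T$-spectrum $Z$, we have $Z^{h\mathbb T}\simeq\lim_qZ^{hC_q}$. By the Milnor sequence, $v^{4e}$ annihilates the homotopy groups of both $Y^{h\mathbb T}$ and $(Y^{tC_p})^{h\mathbb T}$. Thus $T(n+1)\otimes\mathrm{TC}(R)=0$, contradicting Theorem 4.2(3). ∎

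## 5. Constructing Adams operations

In this section we write $\mathrm{MU}$ for $\mathrm{MU}_{(p)}$. An automorphism of $R$ amounts to a bimodule that is free of rank one on each side. We build such a bimodule rationally, and then find a lattice in it.

**Recollection 5.1.** Let $\ell\ne p$ be a prime. The stable Adams conjecture ([Fr]; see also [BK, Theorem 1.8]) states that
$$J\colon\mathrm{BU}_{(p)}\to\mathrm{BSL}_1(\mathbb S_{(p)})$$
is homotopic to $J\circ\Psi^\ell$ as an infinite loop map. Passing to Thom spectra gives an $\mathbb E_\infty$-automorphism $\Psi$ of $\mathrm{MU}$. The target of $J$ is rationally contractible, so $\Psi$ acts on $\mathbb Q\otimes\pi_*\mathrm{MU}\cong H_*(\mathrm{BU};\mathbb Q)$ as $\Psi^\ell$ does. Thus it acts on $\pi_{2j}\mathrm{MU}$ by $\ell^j$.

**Proposition 5.2.** *The ring $R$ admits an Adams operation.*

*Proof.* Let $f\colon\mathrm{MU}\to R$ be the unit. Let $R'$ be $R$ with its $\mathrm{MU}$-algebra structure restricted along $\Psi$, and form the $\mathbb E_3$-ring $\Lambda=R\otimes_{\mathrm{MU}}R'$.

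*Step 1: the homotopy of $\Lambda$.* The kernel of $\pi_*f$ is generated by a subset $\{x_i\}$ of a set of polynomial generators of $\pi_*\mathrm{MU}$. Multiplication gives an equivalence of modules $\bigotimes_i\mathrm{MU}/x_i\simeq R$ [HW, §2]. Since $\Psi$ rescales $x_i$, this class also vanishes in $\pi_*R'$. So $\pi_*(\mathrm{MU}/x_i\otimes_{\mathrm{MU}}R')$ is free over $\pi_*R'$ on $1$ and a class $\tau_i$ of odd degree, and the squarefree monomials in the $\tau_i$ form a basis of $\pi_*\Lambda$. Being graded commutative and torsion free, $\pi_*\Lambda$ is the exterior algebra over $\pi_*R'$ on the $\tau_i$.

We will construct a $\Lambda$-module $P$ with $\pi_*P=\pi_*\Lambda/(\tau_i)=\pi_*R'$.

*Step 2: a rational module.* The free $\mathbb E_2$-$\mathbb Q$-algebra on a class of positive odd degree $s$ has homotopy $H_*(\Omega^2S^{s+2};\mathbb Q)$, which is exterior on that class. Let $Q$ be the tensor product of these free algebras on the $\tau_i$. Multiplication in $\Lambda$ gives a ring map $Q\to\Lambda_{\mathbb Q}$, which makes $\pi_*\Lambda_{\mathbb Q}$ free over $\pi_*Q$. Hence $P'=\Lambda_{\mathbb Q}\otimes_Q\mathbb Q$ is a $\Lambda$-module with $\pi_*P'=\mathbb Q\otimes\pi_*R'$.

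*Step 3: a lattice.* Let $F_\bullet$ be the standard free resolution of $\pi_*R'$ over the exterior algebra $\pi_*\Lambda$. The generators of $F_s$ are indexed by monomials of length $s$ in the $\tau_i$, so their degrees have the parity of $s$. Let $K_s\subseteq F_s$ be the image of $F_{s+1}$. Then $\Sigma^sK_s$ is generated in odd degrees.

We construct modules $\Lambda=P_0\to P_1\to\cdots\to P'$ such that $\pi_*P_s\to\pi_*P'$ has image $\pi_*R'$ and kernel $\Sigma^sK_s$. Given $P_s$, let $P_{s+1}$ be the cofiber of a map from a free module realizing
$$\Sigma^sF_{s+1}\to\Sigma^sK_s\subseteq\pi_*P_s.$$
The map to $P'$ extends over $P_{s+1}$, and there is an exact sequence
$$0\to\pi_*R'\to\pi_*P_{s+1}\to\Sigma^{s+1}K_{s+1}\to0.$$
The submodule generated by the classes of odd degree surjects onto the right-hand term. It maps to zero in $\pi_*P'$, whereas $\pi_*R'$ injects there. It is therefore a complement to $\pi_*R'$, and the induction continues. The colimit $P$ has $\pi_*P=\pi_*R'$.

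*Step 4: the automorphism.* The module $P$ carries commuting actions of $R$ and $R'$, and is free of rank one over $R'$. We obtain a ring map
$$\psi\colon R\to\mathrm{End}_{R'}(P)\simeq R^{\mathrm{op}}\simeq R,$$
where the last equivalence comes from the $\mathbb E_2$-structure and is the identity on homotopy groups. For $x\in\pi_{2j}\mathrm{MU}$, the classes $f(x)\otimes1$ and $1\otimes f(\Psi x)$ agree in $\pi_*\Lambda$. Thus $\psi(f(x))=\ell^jf(x)$. Since $\pi_*f$ is surjective, $\psi$ is an Adams operation. ∎

## 6. The counterexamples

In this section $\psi$ is any Adams operation. We put $L=L_{K(n)}R$ and $I=(p,v_1,\dots,v_{n-1})$, so that $\pi_*L=(\pi_*R[v_n^{-1}])^\wedge_I$. We write $E$ for the height $n$ Lubin–Tate theory over $\overline{\mathbb F}_p$.

### 6.1. Vanishing $K(n+1)$-locally

The cyclotomic extensions of [CSY] form a tower of $T(n)$-local $\mathbb E_\infty$-rings $\mathbb S[\omega^{(n)}_{p^i}]$, with $T(n)$-local colimit $\mathbb S[\omega^{(n)}_{p^\infty}]$. For $i\le\infty$, write
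$$X[\omega^{(n)}_{p^i}]=L_{T(n)}\big(X\otimes\mathbb S[\omega^{(n)}_{p^i}]\big).$$

**Theorem 6.1.**

1. ([CSY, §5.2].) *For finite $i$, there is an equivalence $E[\omega^{(n)}_{p^i}]\simeq\prod_{(\mathbb Z/p^i)^\times}E$. An automorphism $g$ of the formal group over $\overline{\mathbb F}_p$, acting through $E$, permutes the factors by translation by $\det(g)^{\pm1}$. In particular, $\mathbb S[\omega^{(n)}_{p^\infty}]$ is not $K(n)$-acyclic.*
2. ([BMCSY, Theorem B].) *For $T(n)$-local rings $A$, there is a natural equivalence*
$$L_{T(n+1)}K\big(A[\omega^{(n)}_{p^\infty}]\big)\simeq K(A)[\omega^{(n+1)}_{p^\infty}].$$

Let $B_i=R[\omega^{(n)}_{p^i}]$, with $\psi$ acting through $R$. This ring is homotopy commutative.

**Lemma 6.2.** *Let $m\ge1$. For all large $i$, the elements $y-\psi^m(y)$, with $y\in\pi_0B_i$, generate the unit ideal of $\pi_0B_i$.*

*Proof.* We first compare $\psi$ with an automorphism of $E$. By Landweber exactness, there is a map of homotopy ring spectra $\iota\colon R\to E$ with $v_j\mapsto u_ju^{p^j-1}$ for $j<n$ and $v_n\mapsto u^{p^n-1}$. Let $g$ be the central element of the stabilizer group that acts on $\pi_{2j}E$ by $\ell^j$. Its determinant is $\ell^{\pm n}$.

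The maps $\iota\psi$ and $g\iota$ extend to homotopy ring maps $R[v_n^{-1}]\to E$, and these agree on homotopy groups. A map between even Landweber exact spectra is determined by its effect on homotopy groups: there are no phantom maps, and the target has torsion free cohomology on finite complexes with even cells [HS, §2.1]. So $\iota\psi\simeq g\iota$.

A basis of $\pi_*E/I=\overline{\mathbb F}_p[u^{\pm1}]$ over $\pi_*L/I=\mathbb F_p[v_n^{\pm1}]$ exhibits $E$ as a $K(n)$-local sum of even suspensions of $L$. Then $E[\omega^{(n)}_{p^i}]$ is the corresponding sum of suspensions of $B_i$. By Theorem 6.1(1), $\pi_*B_i$ is thus a summand of a finite product of copies of $\pi_*E$. It is therefore even, and is the $I$-completion of a free $\pi_*L$-module [HS, Appendix A]. Reducing modulo $I$, we obtain an isomorphism of rings
$$\overline{\mathbb F}_p[u^{\pm1}]\otimes_{\mathbb F_p[v_n^{\pm1}]}\pi_*B_i/I\;\cong\prod_{(\mathbb Z/p^i)^\times}\overline{\mathbb F}_p[u^{\pm1}].$$

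Let $D=\pi_*B_i/(I,v_n-1)$. Setting $u=1$ identifies the $\overline{\mathbb F}_p$-points of $D$ with $(\mathbb Z/p^i)^\times$. Since $g^{p-1}$ acts trivially on $\overline{\mathbb F}_p[u^{\pm1}]$, the automorphism $\psi^{p-1}$ acts on these points by translation by $\ell^{\pm n(p-1)}$. The finite ring $D$ is graded by $\mathbb Z/(p^n-1)$. So the points of its degree zero part $D_0$ are the orbits of $\mu_{p^n-1}$ on the points of $D$.

Suppose that the ideal in the statement is proper. By $I$-completeness, the kernel of the surjection $\pi_0B_i\to D_0$ lies in every maximal ideal. Hence $\psi^m$ fixes an $\overline{\mathbb F}_p$-point of $D_0$. Translation by $\ell^{mn(p-1)}$ then preserves a nonempty subset of $(\mathbb Z/p^i)^\times$ with fewer than $p^n$ elements. So $\ell^{mn(p-1)}$ has order less than $p^n$ modulo $p^i$, which is false for large $i$. ∎

**Lemma 6.3.** *Let $B=\operatorname{colim}_i\tau_{\ge0}B_i$. For every $m\ge1$, the map $\mathrm{THH}(B)\to\mathrm{THH}(B_{\psi^m}[t])$ is an equivalence.*

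*Proof.* By Lemma 3.3(4), it suffices to show that
$$\mathrm{THH}(B;B_\theta)=B\otimes_{B\otimes B^{\mathrm{op}}}B_\theta$$
vanishes for each positive power $\theta$ of $\psi$. Using Lemma 6.2, write $1=\sum_jc_j(y_j-\theta y_j)$ in $\pi_0B$. The element $\sum_j(c_jy_j\otimes1-c_j\otimes y_j)$ is central in $\pi_*(B\otimes B^{\mathrm{op}})$. It acts as $0$ on $\pi_*B$ and as $1$ on $\pi_*B_\theta$. The Künneth spectral sequence is therefore zero. ∎

*Proof of Theorem B(2).* Put $\theta=\psi^m$. Since $n\geq 1$, the map $B\to R[\omega^{(n)}_{p^\infty}]$ is a $T(n)$-localization, and hence so is $B_\theta[t]\to (R_\theta[t])[\omega^{(n)}_{p^\infty}]$. All the rings involved are $R$-modules, and so are $T(n+1)$-acyclic. Purity and Theorem 6.1(2) therefore give
$$NK(R;\theta)[\omega^{(n+1)}_{p^\infty}]\simeq L_{T(n+1)}NK(B;\theta).$$
The right side vanishes by Lemma 6.3 and Theorem 4.1(2). Since $\mathbb S[\omega^{(n+1)}_{p^\infty}]$ is not $K(n+1)$-acyclic, the Künneth theorem shows that $K(n+1)\otimes NK(R;\theta)=0$. ∎

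### 6.2. Passage to fixed points

It remains to let the fixed point ring act on the twisted polynomial rings. Although $\psi$ is only an $\mathbb E_1$-map, this becomes possible after localization, because $L$ is its own center.

**Lemma 6.4.** *There is a $\mathbb Z$-equivariant ring map $L\otimes L\to L$ whose restriction to the second factor is, equivariantly, the identity.*

*Proof.* The center $\mathfrak Z$ of $L$ is the terminal ring equipped with a ring map $\mathfrak Z\otimes L\to L$ restricting to the identity of $L$. Its underlying spectrum is $\mathrm{map}_{L^e}(L,L)$, where $L^e=L\otimes L^{\mathrm{op}}$ [HA, §5.3.1]. By the universal property, $\psi$ acts on all of this data. It thus suffices to show that the restriction $\mathfrak Z\to L$ to the first factor is an equivalence. This is a nonequivariant question.

Since $L$ is an $\mathbb E_3$-ring, the bimodule $L$ is restricted along a ring map $L^e\to L$ lifting the multiplication. So
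$$\mathfrak Z\simeq\mathrm{map}_L(L\otimes_{L^e}L,\,L).$$
The algebra $K(n)_*L=K(n)_*R[v_n^{-1}]$ is concentrated in even degrees, and classifies strict isomorphisms between two formal group laws of height $n$. By Lazard's theorem it is a filtered colimit of étale $K(n)_*$-algebras (compare [Rav86, §6.1]), so its higher Hochschild homology vanishes. The bar spectral sequence then shows that $L\to L\otimes_{L^e}L$ is a $K(n)$-equivalence. As $L$ is $K(n)$-local, $\mathfrak Z\to L$ is an equivalence. ∎

*Proof of Theorem A.* Adams operations exist by Proposition 5.2. Fix one, fix $k\geq 0$, and put $F=L_{T(n+1)}K(R^{hp^k\mathbb Z})$. By Theorem B, there is a positive multiple $m$ of $p^k$ such that $N=NK(R;\psi^m)$ is $K(n+1)$-acyclic but not $T(n+1)$-acyclic. Put $\theta=\psi^m$.

Lemma 6.4 gives a ring map $L^{hp^k\mathbb Z}\otimes L\to L$ that intertwines $1\otimes\theta$ with $\theta$. It extends to a ring map
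$$L^{hp^k\mathbb Z}\otimes L_\theta[t]\to L_\theta[t]$$
that restricts to the identity on the second factor. Using external products in $K$-theory, we see that $NK(L;\theta)$ is a retract of $K(L^{hp^k\mathbb Z})\otimes NK(L;\theta)$. By purity, $N$ is then $T(n+1)$-locally a retract of $F\otimes N$. In particular,
$$V\otimes F\otimes N\ne0.$$

This spectrum is $K(i)$-acyclic for $i\le n$ because $V$ is, and for $i=n+1$ because $N$ is. If $F$ were $K(n+1)$-local, then $V\otimes F\otimes N$ would also be local with respect to $K(0)\oplus\dots\oplus K(n+1)$, by the smash product theorem [Rav92, Theorem 7.5.6]. It would then be zero. Therefore $F$ is not $K(n+1)$-local. ∎

**Remark 6.5.** The proof of Theorem B(2) shows that $N[\omega^{(n+1)}_{p^\infty}]=0$. Localization at $\mathbb S[\omega^{(n+1)}_{p^\infty}]$ is smashing in $\mathrm{Sp}_{T(n+1)}$ [BCSY]. The argument above therefore also recovers the refinement, proved in [BHLS, §6], that $F$ is not cyclotomically complete.

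## References

[ABG+] V. Angeltveit, A. Blumberg, T. Gerhardt, M. Hill, T. Lawson, M. Mandell, *Topological cyclic homology via the norm*, Doc. Math. 23 (2018).

[AN] B. Antieau, T. Nikolaus, *Cartier modules and cyclotomic spectra*, J. Amer. Math. Soc. 34 (2021).

[Aus] C. Ausoni, *On Ravenel's telescope conjecture and its disproof*, Séminaire Bourbaki, exposé 1242 (2025).

[BCSY] T. Barthel, S. Carmeli, T. Schlank, L. Yanovski, *The chromatic Fourier transform*, arXiv:2210.12822.

[BHLS] R. Burklund, J. Hahn, I. Levy, T. Schlank, *K-theoretic counterexamples to Ravenel's telescope conjecture*, arXiv:2310.17459.

[BHM] M. Bökstedt, W. C. Hsiang, I. Madsen, *The cyclotomic trace and algebraic K-theory of spaces*, Invent. Math. 111 (1993).

[BK] P. Bhattacharya, N. Kitchloo, *The stable Adams conjecture and higher associative structures on Moore spectra*, Ann. of Math. 195 (2022).

[BM] A. Blumberg, M. Mandell, *Localization theorems in topological Hochschild homology and topological cyclic homology*, Geom. Topol. 16 (2012).

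[BMCSY] S. Ben-Moshe, S. Carmeli, T. Schlank, L. Yanovski, *Descent and cyclotomic redshift for chromatically localized algebraic K-theory*, arXiv:2309.07123.

[CLM+] J. Campbell, J. Lind, C. Malkiewich, K. Ponto, I. Zakharevich, *K-theory of endomorphisms, the TR-trace, and zeta functions*, arXiv:2005.04334.

[CMM] D. Clausen, A. Mathew, M. Morrow, *K-theory and topological cyclic homology of henselian pairs*, J. Amer. Math. Soc. 34 (2021).

[CMNN] D. Clausen, A. Mathew, N. Naumann, J. Noel, *Descent and vanishing in chromatic algebraic K-theory via group actions on ring spectra*, Ann. Sci. Éc. Norm. Supér. 57 (2024).

[CSY] S. Carmeli, T. Schlank, L. Yanovski, *Chromatic cyclotomic extensions*, arXiv:2103.02471.

[DGM] B. Dundas, T. Goodwillie, R. McCarthy, *The local structure of algebraic K-theory*, Springer, 2013.

[DMP+] E. Dotto, C. Malkiewich, I. Patchkoria, S. Sagave, C. Woo, *Comparing cyclotomic structures on different models for topological Hochschild homology*, J. Topol. 12 (2019).

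[Fr] E. Friedlander, *The infinite loop Adams conjecture via classification theorems for $\mathcal F$-spaces*, Math. Proc. Cambridge Philos. Soc. 87 (1980); and *The stable Adams conjecture*, arXiv:2608.23797.

[HA] J. Lurie, *Higher algebra*, 2017.

[HHR] M. Hill, M. Hopkins, D. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).

[Hov] M. Hovey, *Bousfield localization functors and Hopkins' chromatic splitting conjecture*, Contemp. Math. 181 (1995).

[HS] M. Hovey, N. Strickland, *Morava K-theories and localisation*, Mem. Amer. Math. Soc. 139 (1999).

[HW] J. Hahn, D. Wilson, *Redshift and multiplication for truncated Brown–Peterson spectra*, Ann. of Math. 196 (2022).

[KMN] A. Krause, J. McCandless, T. Nikolaus, *Polygonic spectra and TR with coefficients*, arXiv:2302.07686.

[LM] A. Lindenstrauss, R. McCarthy, *On the Taylor tower of relative K-theory*, Geom. Topol. 16 (2012).

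[LMMT] M. Land, A. Mathew, L. Meier, G. Tamme, *Purity in chromatically localized algebraic K-theory*, J. Amer. Math. Soc. 37 (2024).

[MR] M. Mahowald, C. Rezk, *Brown–Comenetz duality and the Adams spectral sequence*, Amer. J. Math. 121 (1999).

[NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).

[Rav84] D. Ravenel, *Localization with respect to certain periodic homology theories*, Amer. J. Math. 106 (1984).

[Rav86] D. Ravenel, *Complex cobordism and stable homotopy groups of spheres*, Academic Press, 1986.

[Rav92] D. Ravenel, *Nilpotence and periodicity in stable homotopy theory*, Ann. of Math. Stud. 128, 1992.

[Rav26] D. Ravenel, *Cyclotomic extensions in stable homotopy theory*, arXiv:2606.08166.
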